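\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\ub}{\underline u}
\newcommand{\Lb}{\underline L}
\newcommand{\Hb}{\underline H}
\newcommand{\Db}{\underline D}
\newcommand{\Eb}{\underline E}
\newcommand{\Pib}{\underline\Pi}
\newcommand{\etab}{\underline\eta}
\newcommand{\alb}{\underline\alpha}
\newcommand{\beb}{\underline\beta}
\newcommand{\omb}{\underline\omega}
\newcommand{\tb}{\underline t}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\mg}{\mathring\gamma}
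\newcommand{\mn}{\mathring\nabla}
\newcommand{\md}{\mathring\Delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sHb}{\underline{\mathsf H}}
\newcommand{\sG}{\mathsf G}
\newcommand{\sV}{\mathsf V}
\newcommand{\sL}{\mathsf L}

\title{An optimal threshold for trapped surface formation\\ in the Einstein--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Einstein--Maxwell system without symmetry, for a pulse of unit width that arrives from arbitrarily far away and whose first $N\ge6$ angular derivatives have size at most $a^{1/2}$. We prove that a trapped surface forms as soon as the incoming energy per unit solid angle exceeds $Ca^{2/(N+2)}$ in a single direction, and that this threshold is optimal up to the value of $C$. If the lower bound holds in every direction, then $Ca^{1/(N+1)}$ is enough. An and Athanasiou required $a$ in every direction, and An and Luk, in vacuum, required $Ca^{1/2}$ in every direction. We assume no bound on derivatives of the data in the outgoing null direction.
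\end{abstract}

\section{Introduction}

\subsection{Background}
We consider solutions $(\mathcal M,g,F)$ of the $(3+1)$-dimensional Einstein--Maxwell system
\begin{equation}\label{EM}
\Ric_{\mu\nu}=F_{\mu\lambda}F_\nu{}^\lambda-\tfrac14g_{\mu\nu}F_{\lambda\tau}F^{\lambda\tau},\qquad dF=0,\qquad d{*F}=0 .
\end{equation}
A closed spacelike surface is \emph{trapped} if both of its future null expansions are negative everywhere. By Penrose's theorem \cite{Pen}, such a surface in a development of non-compact Cauchy data forces geodesic incompleteness. We ask how little incoming radiation is enough to produce one.

To compare the known results, rescale so that the pulse has unit width. Let $a^{1/2}$ bound the radiation field and its angular derivatives, and let $f(\theta)\ls a$ be the incoming energy per unit solid angle.

\subsubsection{The Einstein vacuum case}
Christodoulou \cite{Chr} proved that a trapped surface forms if $\inf f\gtrsim a$ and $a$ is large. An \cite{An} gave a short proof of a scale-critical version from past null infinity. Klainerman and Rodnianski \cite{KR} introduced a parabolic scaling. In a finite region, and for $f$ comparable in all directions, it allows an angular derivative to cost a small multiple of $f^{1/2}$. An and Luk \cite{AL} lowered the threshold to $\inf f\ge Ca^{1/2}$, assuming seven angular derivatives and no null derivative.

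Klainerman, Luk and Rodnianski \cite{KLR} showed that at the level $f\gtrsim a$ one direction suffices; see also Le \cite{Le}, and An and Han \cite{AH} for the scale-critical case. Recent related work treats perturbations of naked singularities \cite{LL} and the collision of two beams \cite{Li}.

\subsubsection{The Einstein--Maxwell case}
Yu \cite{Yu} treated \eqref{EM} in a finite region. An and Athanasiou \cite{AA} reached past null infinity. Assuming bounds on $15$ angular and $3$ null derivatives, they solved the equations down to radius $a/4$ and found a trapped surface when $\inf f\ge a$. Criteria of the same type are known for Yang--Mills, scalar and charged scalar fields \cite{AMY,ZHV,SW}.

\subsection{Main Results}
As in \cite{AA}, we use a double null foliation $(u,\ub)$. The data are Minkowskian on the incoming cone $\Hb_0=\{\ub=0,\ u_\infty\le u<0\}$, whose spheres have radius $|u|$. On the outgoing cone $H_{u_\infty}=\{u=u_\infty,\ 0\le\ub\le1\}$ they are smooth, with shear $\hat\chi$ and Maxwell component $\alpha_F=F(\cdot,\partial_{\ub})$.

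Regard $\psi=(|u_\infty|^{-1}\hat\chi_{AB},(\alpha_F)_A)$ as a pair of covariant tensors on the unit sphere, whose connection is $\mn$. Write $\|\psi\|(\theta)$ for the norm in $L^2(0\le\ub\le1)$ along the generator $\theta$. We fix an integer $N\ge6$ and assume
\begin{equation}\label{H}
\sup_\theta\sum_{i\le N}\|\mn^i\psi\|(\theta)\le a^{1/2},\qquad a\ge1,\qquad |u_\infty|\ge C_0a^{1/2}.
\end{equation}
With norms taken in the induced metric, put
\[
f(\theta)=\int_0^1|u_\infty|^2\big(|\hat\chi|^2+|\alpha_F|^2\big)(u_\infty,\ub,\theta)\,d\ub .
\]
The constants $C_0,\dots,C_3$ below depend only on $N$. The first theorem is an existence result.

\begin{theorem}\label{T1}
Assume \eqref{H} and let $A=\max\{\sup f^{1/2},\,a^{1/(N+2)}\}$. Then \eqref{EM} has a unique smooth solution in the region $u_\infty\le u\le-C_1A$, $0\le\ub\le1$.
\end{theorem}

The next two are criteria for the formation of trapped surfaces.

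\begin{theorem}\label{T2}
Assume \eqref{H}. If $f(\theta_0)\ge C_2\,a^{2/(N+2)}$ for one direction $\theta_0$, then the maximal development of the data contains a trapped sphere.
\end{theorem}

\begin{theorem}\label{T3}
Assume \eqref{H}. If $f(\theta)\ge C_3\,a^{1/(N+1)}$ for every direction $\theta$, then the maximal development of the data contains a trapped sphere.
\end{theorem}

The last one shows that in Theorem \ref{T2} only the constant can be improved.

\begin{theorem}\label{T4}
There is $c=c(N)>0$ with the following property. For every large $a$ and all $|u_\infty|$ large in terms of $a$, there are vacuum data satisfying \eqref{H} and $\sup f\ge c\,a^{2/(N+2)}$ whose maximal development contains no trapped surface. These data also satisfy $|\partial_{\ub}^j\mn^i\psi|\le a^{1/2}$ for $i\le N$ and $j\le3$.
\end{theorem}

The upper bound assumed in \cite{AA}, read with the weight $|u_\infty|$ that its scale-invariant norms carry, implies \eqref{H} with $N=15$ and with $a$ multiplied by a constant. For those data the condition $\inf f\ge a$ may therefore be replaced by either
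\[
\sup f\ge Ca^{2/17}\qquad\text{or}\qquad\inf f\ge Ca^{1/16}.
\]
To our knowledge these thresholds are new also in vacuum. If $|u_\infty|\gg\sup f$, the Raychaudhuri equation shows that the spheres of $H_{u_\infty}$ are not trapped, so the trapped surface arises in evolution. Pulses of arbitrary width are treated in Section \ref{scal}. We do not prove that the exponent in Theorem \ref{T3} is optimal.

\subsection{New Ingredients}
A pulse of amplitude $A$ and angular frequency $\lambda$ has $a^{1/2}\approx A\lambda^N$. One expects it to be weak for $|u|\gg A$, and not to diffract for $|u|\gg\lambda^2$. A beam of angular width $1/\lambda$ carries energy $A^2\lambda^{-2}$. Theorem \ref{T2} corresponds to $A^2\lambda^{-2}\gg\lambda^2$. Theorem \ref{T3} corresponds to $A^2\gg\lambda^2$, which for data of a single scale is the regime of \cite{KR}.

\begin{enumerate}
\item The parabolic scaling turns the problem into a small data problem on a sphere of large radius; for related uses of scaling see \cite{RT,Ca}. We solve it in uniformly local norms \cite{Kato} with a slowly varying envelope. Since $f$ controls no $\ub$-derivative, we use the renormalized energy estimates of Luk and Rodnianski \cite{LR} and of \cite{AL}. In our variables the system is triangular up to quadratic terms, uniformly up to past null infinity.

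\item The deformed spheres of \cite{KLR,AH} lie on $\Hb_1$. For a narrow beam they approach the vertex, where the rest of the data cannot be controlled. Our sphere lies on $\Hb_1$ only over the beam. It crosses the pulse over an annulus and closes up on the flat cone $\Hb_0$. The crossing involves pointwise values of the shear, which we control only in $L^2$. A concave reparametrization of $\ub$ absorbs them.

\item A beam with $A\approx\lambda^2$ can be obtained by boosting one fixed weak wave. This gives Theorem \ref{T4}.
\end{enumerate}

\section{Setting, equations and notations}

\subsection{Double null foliation}
The metric is
\[
g=-4\Omega^2du\,d\ub+\slashed g_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu),
\]
with $\Omega=1$ on both initial hypersurfaces and $b=0$ on $\Hb_0$. Let $D,\Db$ be the Lie derivatives along $L=\partial_{\ub}$ and $\Lb=\partial_u+b$, restricted to the spheres. Let $\nabla$ and $K$ be the connection and Gauss curvature of the spheres. Put
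\[
\Pi=\tfrac12D\slashed g,\quad \Pib=\tfrac12\Db\slashed g,\quad W=\log\Omega,\quad\omega=DW,\quad\omb=\Db W .
\]
The torsion forms satisfy $\eta+\etab=2\nabla W$ and $Db=-2\Omega^2(\eta-\etab)^\sharp$. We write $({}^*\nabla)_A=\epsilon_{AB}\nabla^B$, $\curl\xi=\epsilon^{AB}\nabla_A\xi_B$ and $(\mathcal S\xi)_{AB}=\nabla_A\xi_B+\nabla_B\xi_A$. For a symmetric tensor $P$ we put $\cC P=\dv P-\nabla\tr P$.

The null structure equations \cite[Chapter 1]{Chr}, with the Ricci terms retained, are the following and their conjugates:
\begin{equation}\label{str}
\begin{aligned}
D(\Omega^{-2}\tr\Pi)&=-\Omega^{-2}\big(|\Pi|^2+\Ric(L,L)\big),\\
\Db\Pi&=\Omega^2(\mathcal S\eta+2\eta\otimes\eta-K\slashed g+\Ric|_S)-\tfrac12\tr\Pib\,\Pi-\tfrac12\tr\Pi\,\Pib+\Pi\Pib+\Pib\Pi,\\
D\eta&=\cC\Pi+\tr\Pi\,\etab-\Ric(L,\cdot),\\
D\omb&=\Omega^2(K+2\eta\cdot\etab-|\eta|^2)+\tfrac14\tr\Pi\tr\Pib-\tfrac12\hat\Pi\cdot\hat\Pib+r,\\
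DK&=\dv\cC\Pi-\tr\Pi\,K .
\end{aligned}
\end{equation}
Here $r$ is a constant linear combination of $\Ric(L,\Lb)$ and $\Omega^2\tr\Ric|_S$.

We use the local existence theorem in this form: \emph{smooth characteristic data have a unique smooth development in a one-sided neighbourhood of any compact part of the two initial hypersurfaces}. See \cite{Re,Luk}, and \cite{MY} for the Einstein--Yang--Mills system, of which \eqref{EM} is a special case.

\subsection{The rescaled variables}
Given $\mu\ge1$ with $\mu^2\le|u_\infty|$, put $x=\mu^2/|u|$, $v=\ub$ and $x_0=\mu^2/|u_\infty|$. Then $g=\mu^2x^{-2}\tilde g$ and $F=\mu\tilde F$, where
\begin{equation}\label{gt}
\tilde g=-4\Omega^2dx\,dv+\gamma_{AB}(d\theta^A-b^Adx)(d\theta^B-b^Bdx).
\end{equation}
From now on $b$, $\Lb=\partial_x+b$, $\Db$, $\omb$, $K$, norms and traces refer to $\tilde g$, except that $\psi$ is always measured on the unit sphere. Let $\mg$ be the round metric of radius $\mu$ and $\md$ its Laplacian. Define
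\begin{gather*}
X=\frac{D\gamma}{2x},\qquad Y=\tfrac12\Db\gamma,\qquad E=\frac\eta x,\qquad\Eb=\frac\etab x,\\
\alpha=\tilde F(\cdot,L),\qquad\alb=\tilde F(\cdot,\Lb),\qquad\rho=\frac{\tilde F(\Lb,L)}{2\Omega^2},\qquad\sigma=\tilde F_{12},
\end{gather*}
and define $t,\tb,k$ by
\begin{equation}\label{deft}
\tr X=\Omega^2(2\mu^{-2}+xt),\qquad \tr Y=\Omega^2\tb+\frac{2(1-\Omega^2)}x,\qquad K=\mu^{-2}+xk .
\end{equation}
On $v=0$ we have $\gamma=\mg$, and $W,b,Y,E,\Eb,t,k,\rho,\sigma,\alb$ vanish. On $x=x_0$ we have $W=0$ and
\begin{equation}\label{conv}
|\mn^i(\hat X,\alpha)|_{\mg}=\mu^{-2-i}|\mn^i\psi|,\qquad\int_0^1(|\hat X|^2+|\alpha|^2)\,dv=\mu^{-4}f .
\end{equation}

\subsection{The equations}
We group the unknowns as
\[
\cX=(X,\alpha),\qquad\cY=(Y,\alb),\qquad\cZ=(E,\Eb,\rho,\sigma,t,\mu^{-2}),\qquad\cZ'=(\cZ,\nabla\cZ,k).
\]
A product of such symbols denotes a finite sum of contractions. The coefficients may contain $\gamma^{\pm1}$, the area form, powers of $\Omega$ and nonnegative powers of $x$. We write $Q$ for terms of the form $(\cX,\cY,\cZ)(\cY,\cZ)$. We write $R$ for terms of the forms
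\[
Q,\qquad\nabla Q,\qquad\nabla\cX\,(\cY,\cZ),\qquad(\cX,\cY,\cZ)(\nabla\cY,\cZ').
\]
Neither $Q$ nor $R$ contains a product of two factors from $\cX$.

Apply \eqref{str} to the metric $\mu^{-2}g$. Its spheres carry the metric $x^{-2}\gamma$ and its incoming generator is $x^2\Lb$, so that $\Pi=X/x$ and $\Pib=Y-\gamma/x$. Its Ricci tensor is $x^2$ times the stress tensor of $(\tilde g,\tilde F)$. With
\[
P[\xi]=\Omega^2\big(\mathcal S\xi+(\tfrac t2-k)\gamma\big),
\]
substitution gives
\begin{align}
Dt&=-\Omega^{-2}(|X|^2+|\alpha|^2),&\Db\tb&=2x^{-2}(\Omega^{-2}-1)+\cY\cY,\label{et}\\
\Db X&=P[E]+Q,&DY&=X+x(P[\Eb]+Q),\label{eX}\\
DE&=\cC X+x\cX\cZ,&\Db(x\Eb)&=\cC Y-2E+x\cY\cZ,\label{eE}\\
\Db\omega&=x\big(\Omega^2(k-\tfrac t2)+Q\big),&D\omb&=x\big(\Omega^2(k-\tfrac t2)+Q\big),\label{eW}\\
Dk&=\dv\cC X-K\tr X,&\Db(xk)&=\dv\cC Y-K\tr Y.\label{ek}
\end{align}
The Maxwell equations are conformally invariant. They read
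\begin{align}
\Db\alpha&=\Omega^2(\nabla\rho+{}^*\nabla\sigma)+Q,&D(\rho,\sigma)&=(\dv\alpha,-\curl\alpha)-x\tr X\,(\rho,\sigma),\label{M1}\\
\Db(\rho,\sigma)&=-(\dv\alb,\curl\alb)-\tr Y\,(\rho,\sigma),&D\alb&=\Omega^2(-\nabla\rho+{}^*\nabla\sigma)+Q.\label{M2}
\end{align}

\subsection{The renormalized equations}
Define
\[
\beta=\cC X,\qquad\beb=\frac{\cC Y-E}x,\qquad m=\frac{k-\dv E+\mu^{-2}\tr Y}x .
\]
All three vanish on $v=0$, with the possible exception of $\beta$. Since $E+\Eb=2\nabla W/x$, we have $\curl\Eb=-\curl E$.

\begin{lemma}
The following equations hold:
\begin{align}
\Db\beta&=\Omega^2(\nabla k-{}^*\nabla\curl E-\tfrac12\nabla t)+R,&D(k,\curl E)&=(\dv\beta,\curl\beta)+R,\label{B1}\\
D\beb&=\Omega^2(\nabla k-{}^*\nabla\curl\Eb-\tfrac12\nabla t)+R,&\Db(k,\curl\Eb)&=(\dv\beb-m,\curl\beb)+R,\label{B2}
\end{align}
\begin{align}
Dm&=\nabla\cX\,\cZ+(\cX,\cZ)\cZ'+\mu^{-2}Q,\label{em}\\
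\Db\big(x(k-\dv\Eb)\big)&=2\dv E-\mu^{-2}\tr Y+x(\nabla\cY\,\cZ+\cY\cZ').\label{emb}
\end{align}
\end{lemma}

\begin{proof}
We use the commutation formulae
\begin{equation}\label{comm}
[D,\nabla]\phi=x\nabla X*\phi,\qquad[\Db,\nabla]\phi=\nabla Y*\phi,
\end{equation}
and the identities $\cC(\mathcal S\xi)=-{}^*\nabla\curl\xi+2K\xi$ and $\cC(h\gamma)=-\nabla h$. These identities give
\[
\cC P[E]=\Omega^2(\nabla k-{}^*\nabla\curl E-\tfrac12\nabla t)+R,
\]
and the same with $\Eb$. Applying $\cC$ to \eqref{eX} gives the equation for $\beta$. It also gives $D\cC Y=\beta+x(\cC P[\Eb]+R)$, and subtracting the equation for $DE$ gives the equation for $\beb$.

The equations for $Dk$ and $D\curl E$ come from \eqref{ek} and \eqref{eE}. Inserting $\cC Y=E+x\beb$ in \eqref{ek} and \eqref{eE} yields
\[
\Db k=\dv\beb-m-k\tr Y,\qquad\Db\Eb=\beb-x^{-1}(E+\Eb)+\cY\cZ,
\]
and the singular term is curl free. This proves \eqref{B1} and \eqref{B2}.

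Next,
\begin{align*}
D(k-\dv E)&=-\mu^{-2}\tr X+x(\nabla\cX\,\cZ+\cX\cZ'),\\
D\tr Y&=\tr X+x(\tr P[\Eb]+Q).
\end{align*}
The terms $\mu^{-2}\tr X$ cancel in $D(xm)$, which proves \eqref{em}. Finally, \eqref{emb} is the second equation in \eqref{ek} minus the divergence of the second equation in \eqref{eE}.
\end{proof}

\subsection{Norms}
An \emph{envelope} is a function $\ve:S^2\to[\mu^{-2},\ve_0]$ such that $\log\ve$ is $1$-Lipschitz for $\mg$. Here $\ve_0$ is a small absolute constant. For a disc $U$ of $\mg$-radius $1$, let $\ve_U$ be the value of $\ve$ at its centre, and put
\[
|\phi|_s=|\phi|_{s,U}(x,v)=\sum_{j\le s}\|\nabla^j\phi\|_{L^2(U,\gamma)} .
\]
We use the mixed spaces
\[
\sS=L^\infty_xL^\infty_v,\quad\sH=L^\infty_xL^2_v,\quad\sHb=L^\infty_vL^2_x,\quad\sG=L^2_vL^\infty_x,\quad\sV=L^2_xL^2_v,\quad\sL=L^\infty_xL^1_v,
\]
where the norm on the right is taken first. For each such space $\mathsf B$, set
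\[
\|\phi\|_{\mathsf B^s}=\sup_U\ve_U^{-1}\big\||\phi|_{s,U}\big\|_{\mathsf B}.
\]
The doubled disc $2U$ is covered by boundedly many unit discs, on which $\ve$ is comparable to $\ve_U$. Replacing $U$ by $2U$ therefore changes these norms only by a constant factor. Finally, put
\begin{multline*}
\cN=\|\cX\|_{\sH^4\cap\sG^3}+\|\cY\|_{\sHb^4\cap\sS^3}+\|E,\Eb,\rho,\sigma\|_{\sH^4\cap\sHb^4\cap\sS^3}\\
+\|\beb\|_{\sHb^3}+\|t,\tb\|_{\sS^4}+\|m,\omb/x,W/x^2\|_{\sS^3}.
\end{multline*}

\section{The preliminary estimates}

\subsection{Setting up the bootstrap argument}
Sections 3 and 4 prove the following statement. Its constants do not depend on $\mu$, $x_0$ or the envelope.

\begin{proposition}\label{main}
There is $\ve_0>0$ such that the following holds. Let $\ve$ be an envelope, and suppose that on $x=x_0$
\begin{equation}\label{data}
\sum_{i\le6}\Big(\int_0^1|\mn^i(\hat X,\alpha)|_{\mg}^2\,dv\Big)^{1/2}\le\ve(\theta)\qquad\text{for all }\theta .
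\end{equation}
Then there is a unique smooth solution on $[x_0,1]\times[0,1]\times S^2$, and it satisfies $\cN\ls1$.
\end{proposition}

Consider a smooth solution for $x_0\le x\le x_1\le1$, $0\le v\le1$, and assume that
\begin{equation}\label{boot}
\cN\le M,\qquad\tfrac12\mg\le\gamma\le2\mg,\qquad|b|\le1 ,
\end{equation}
where $M\ge1$ and $M^2\ve_0\le1$. Implicit constants will not depend on $M$. A quantity is called \emph{bounded} in a norm if that norm is $\ls1$.

\subsection{The initial data}
\begin{lemma}\label{init}
On $x=x_0$, pointwise, the following are $O(\ve)$:
\begin{itemize}
\item $(\gamma-\mg)/x_0$ and $t$, with six angular derivatives;
\item $\rho,\sigma,E,\Eb$, with five;
\item $k,Y,\tb,\alb,m,\omb/x_0$, with four.
\end{itemize}
\end{lemma}

\begin{proof}
Here $\Omega=1$, $\Eb=-E$ and $\tb=\tr Y$. The $D$-equations form a triangular system of ordinary differential equations along each generator, with trivial initial values.

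The first block is $D\gamma=2x_0\hat X+x_0(2\mu^{-2}+x_0t)\gamma$ together with the equation for $t$. By \eqref{data}, its sources and six of their $\mn$-derivatives are $O(\ve)$ in $L^1_v$. Gr\"onwall's inequality gives the first claim. In particular $\nabla$ and $\mn$ may be interchanged at the orders in question.

The remaining blocks are linear, and are solved in the order $(\rho,\sigma)$, $E$, $k$, $(Y,\alb)$, $m$, $\omb$. The sources contain one derivative of the data for the first two blocks, and two derivatives for the others.
\end{proof}

Taking $\mu^2=|u_\infty|$ and $\ve=a^{1/2}/|u_\infty|$ in Lemma \ref{init}, we see that \eqref{H} with $C_0$ large implies
\begin{equation}\label{fpsi}
\tfrac12\|\psi\|^2\le f\le2\|\psi\|^2 .
\end{equation}

\subsection{Sobolev embedding and the error terms}
We have $|\nabla|\phi||\le|\nabla\phi|$ and $\gamma\approx\mg$. Hence the scalar embeddings $H^1\subset L^4$ and $W^{1,4}\subset L^\infty$ on $U$ hold for tensors, with uniform constants. It follows that $\sup_U|\phi|\ls|\phi|_2$ and $|\phi\phi'|_s\ls\langle\phi,\phi'\rangle_s$, where
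\[
\langle\phi,\phi'\rangle_s=|\phi|_s|\phi'|_s\quad(s=2,3),\qquad\langle\phi,\phi'\rangle_4=|\phi|_4|\phi'|_3+|\phi|_3|\phi'|_4 .
\]
Since $\nabla W=\frac x2(E+\Eb)$, we have $\|W/x\|_{\sS^4}\ls M$. So multiplication by a power of $\Omega$ is harmless up to order four. Since $k=\dv E+xm-\mu^{-2}\tr Y$, we have
\[
\|\cZ'\|_{\sH^3\cap\sHb^3\cap\sS^2}\ls M .
\]

\begin{lemma}\label{err}
The following quantities are bounded in the stated norms:
\begin{enumerate}
\item $Q$ in $\sV^4\cap\sG^3$, and $R$ in $\sV^3$;
\item $\cX\cX$ in $\sL^4$, and $\nabla\cX\,\cZ+(\cX,\cZ)\cZ'$ in $\sL^3$;
\item $\cY\cY$ in $\sHb^4$, $\cY\cZ$ in $\sS^3$, and $\nabla\cY\,\cZ+\cY\cZ'$ in $\sHb^3$.
\end{enumerate}
In $R$ one may also admit $\beb$ in place of $\nabla\cY$.
\end{lemma}

\begin{proof}
Combine the product estimate with H\"older's inequality in the forms
\[
\sS\cdot\mathsf B\subset\mathsf B,\qquad\sG\cdot\sHb\subset\sV,\qquad\sH\cdot\sH\subset\sL ,
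\]
and with the inclusions $\sS\subset\sG\subset\sH\subset\sV$ and $\sS\subset\sHb\subset\sV$. For example, in $\langle\cX,\cY\rangle_4$ the term $|\cX|_4|\cY|_3$ lies in $\sH\cdot\sS$, and $|\cX|_3|\cY|_4$ lies in $\sG\cdot\sHb$. Each product has size $\ls M^2\ve_U^2\le\ve_U$.
\end{proof}

\subsection{Estimates for transport equations}
\begin{lemma}\label{trans}
For $s=3,4$,
\begin{align*}
|\phi|_{s,U}(x,v)&\ls|\phi|_{s,U}(x,0)+\int_0^v\big(|D\phi|_s+\langle X,\phi\rangle_s\big)_U\,dv',\\
|\phi|_{s,U}(x,v)&\ls|\phi|_{s,2U}(x_0,v)+\int_{x_0}^x\big(|\Db\phi|_s+\langle Y,\phi\rangle_s\big)_{2U}\,dx'.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{comm},
\[
\big|\Lb|\nabla^j\phi|\big|\ls|\nabla^j\Db\phi|+\sum_{i\le j}|\nabla^iY||\nabla^{j-i}\phi| .
\]
Integrate along the integral curves of $\Lb$ and take the $L^2(U)$ norm. The curves stay in $2U$ because $|b|\le1$, and their flow has bounded Jacobian because $\tr Y$ is bounded. The argument for $L$ is the same.
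\end{proof}

In each application below, the commutator $\langle X,\phi\rangle_s$ or $\langle Y,\phi\rangle_s$ is a product of two quantities controlled by $\cN$. It is bounded as in Lemma \ref{err}, and we do not mention it again.

\subsection{Elliptic estimates}
\begin{lemma}\label{ell}
For a $1$-form $\xi$ and a symmetric $2$-tensor $P$,
\begin{align*}
|\xi|_{4,U}&\ls\big(|\dv\xi|_3+|\curl\xi|_3+|\xi|_3\big)_{2U},\\
|P|_{4,U}&\ls\big(|\cC P|_3+|\tr P|_4+|P|_3\big)_{2U}.
\end{align*}
\end{lemma}

\begin{proof}
Regard $T=\nabla^3\xi$ as a $1$-form in its last index. Then
\[
|\nabla T|^2=|\dv T|^2+|\curl T|^2+\nabla_A(T_B\nabla^BT^A-T^A\dv T)+K*T*T .
\]
Multiply by the square of a cutoff and integrate by parts. Commuting $\nabla^3$ with $\dv$ and $\curl$ costs $|K|_2|\xi|_2\ls|\xi|_2$. The same argument applies to $P$, because $\dv P=\cC P+\nabla\tr P$ and $\curl P$ is a rotation of $\cC P$.
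\end{proof}

\section{Energy estimates and the existence theorem}

\subsection{Energy estimates}
The estimates must be made in the order given. Each linear term is bounded by an earlier step, and each quadratic term by Lemma \ref{err}.

\begin{proposition}\label{p1}
$t$ is bounded in $\sS^4$, and $m$ is bounded in $\sS^3$.
\end{proposition}

\begin{proof}
Apply Lemmas \ref{trans} and \ref{err} to \eqref{et} and \eqref{em}.
\end{proof}

\begin{proposition}\label{p2}
We have
\begin{align*}
\|\alpha\|_{\sH^4}+\|\rho,\sigma\|_{\sH^4\cap\sHb^4}+\|\alb\|_{\sHb^4}&\ls1,\\
\|\beta\|_{\sH^3}+\|k,\curl E\|_{\sH^3\cap\sHb^3}+\|\beb\|_{\sHb^3}&\ls1 .
\end{align*}
\end{proposition}

\begin{proof}
Take for $(\phi_1,\phi_2)$ one of the pairs $(\alpha,(\rho,\sigma))$ and $((\rho,\sigma),\alb)$, with $s=4$, or one of the pairs $(\beta,(k,\curl E))$ and $((k,\curl\Eb),\beb)$, with $s=3$. By \eqref{M1}--\eqref{B2}, each satisfies
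\[
\Db\phi_1=\Omega^{2\iota}\mathcal A\phi_2+G_1,\qquad D\phi_2=-\Omega^{2-2\iota}\mathcal A^*\phi_1+G_2 .
\]
Here $\iota\in\{0,1\}$, $\mathcal A$ is a first order operator with parallel coefficients, and $\mathcal A^*$ is its formal adjoint. By Lemma \ref{err} and Proposition \ref{p1}, the sources $G_i$ are bounded in $\sV^s$.

Commute with $\nabla^j$, $j\le s$. The new terms are estimated in $L^2(U)$ by
\[
\langle Y,\phi_1\rangle_s,\qquad\langle X,\phi_2\rangle_s,\qquad|\nabla W|_{s-1}|\phi_i|_s,\qquad|K|_{s-1}|\phi_i|_{s-1}.
\]
After division by $\ve_U$, these are bounded in $\sV$ as in Lemma \ref{err}. Thus, with $\Phi_i=\nabla^j\phi_i$,
\[
\Lb\big(\Omega^{2-4\iota}|\Phi_1|^2\big)+L|\Phi_2|^2=\Omega^{2-2\iota}\dv(\Phi_1*\Phi_2)+O\big(|\Phi_1|^2+|\Phi_2|^2+|G|^2\big),
\]
with $G$ bounded in $\sV^0$. We used that $\omb$ is bounded pointwise, and we included the term $X*\Phi_2$ in $G$.

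Multiply by the square of a cutoff $\zeta(\theta)$ equal to $1$ on $U$ and supported in $2U$, and integrate over $[x_0,x]\times[0,v]\times S^2$. The variation of the area element produces terms of the kinds already listed. Derivatives of $\zeta$ and $\Omega$ produce terms $O(|\Phi_1|^2+|\Phi_2|^2)$ on $2U$. The initial fluxes are bounded by \eqref{data} and Lemma \ref{init}. Hence
\[
\mathcal E(x,v)=\sup_U\ve_U^{-2}\Big(\int_0^v|\phi_1|_s^2(x,v')\,dv'+\int_{x_0}^x|\phi_2|_s^2(x',v)\,dx'\Big)
\]
satisfies
\[
\mathcal E(x,v)\ls1+\int_{x_0}^x\mathcal E(x',v)\,dx'+\int_0^v\mathcal E(x,v')\,dv' .
\]
Gr\"onwall's inequality in two variables gives $\mathcal E\ls1$.
\end{proof}

\subsection{Estimates for the Ricci coefficients and Maxwell components}
\begin{proposition}\label{p3}
We have
\[
\|\rho,\sigma,\alb\|_{\sS^3}+\|E\|_{\sS^3\cap\sH^4\cap\sHb^4}+\|\cX\|_{\sG^3\cap\sH^4}\ls1 .
\]
\end{proposition}

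\begin{proof}
The $\sS^3$ bounds follow from the $D$-equations in \eqref{M1}, \eqref{M2} and \eqref{eE}, whose right sides are bounded in $\sH^3$. Now $\curl E$ and $\dv E=k-xm+\mu^{-2}\tr Y$ are bounded in $\sH^3\cap\sHb^3$. Lemma \ref{ell} gives the top order bounds for $E$.

By \eqref{eX} and \eqref{M1}, $\Db\cX$ is then bounded in $\sV^3$, so Lemma \ref{trans} bounds $\cX$ in $\sG^3$. Finally, $\cC X=\beta$ is bounded in $\sH^3$, and $\tr X$ is bounded in $\sS^4$ by \eqref{deft}. Lemma \ref{ell} bounds $X$ in $\sH^4$.
\end{proof}

\begin{proposition}\label{p4}
$\Eb$ is bounded in $\sS^3\cap\sH^4\cap\sHb^4$.
\end{proposition}

\begin{proof}
From $\Db(x\Eb)=x\beb-E+x\cY\cZ$ we get
\[
x|\Eb|_3\ls x\ve_U+\int_{x_0}^x\big(x'|\beb|_3+|E|_3\big)_{2U}\,dx'\ls x\ve_U .
\]
From \eqref{emb} we get
\[
|k-\dv\Eb|_{3,U}\ls\ve_U+\frac1x\int_{x_0}^x|E|_{4,2U}\,dx'.
\]
After division by $\ve_U$, the right side is bounded in $\sH$ by Minkowski's inequality, and in $\sHb$ by Hardy's inequality. Since $\curl\Eb=-\curl E$, Lemma \ref{ell} completes the proof.
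\end{proof}

\begin{proposition}\label{p5}
We have
\[
\|Y,\omb/x,W/x^2\|_{\sS^3}+\|\tb\|_{\sS^4}+\|Y\|_{\sHb^4}\ls1 .
\]
\end{proposition}

\begin{proof}
The bounds for $Y$ and $\omb/x$ in $\sS^3$ follow from the $D$-equations in \eqref{eX} and \eqref{eW}. Integrating $\Db W=\omb$ from $x_0$ gives $|W|_3\ls x^2\ve_U$.

The formula $\nabla W=\frac x2(E+\Eb)$ now bounds $W/x$ in $\sS^4$. It also gives $|W|_5\ls x\ve_U\,\mathfrak g$, where $\mathfrak g=1+\ve_U^{-1}|E+\Eb|_4$ is bounded in $L^\infty_vL^2_x$. One integration by parts with a cutoff gives $|W|_{4,U}^2\ls|W|_{3,2U}|W|_{5,2U}$. Therefore
\[
\int_{x_0}^{x_1}x^{-2}|W|_4\,dx\ls\ve_U\int_{x_0}^{x_1}x^{-1/2}\mathfrak g^{1/2}\,dx\le\ve_U\Big(\int_0^1x^{-2/3}dx\Big)^{3/4}\|\mathfrak g\|_{L^2_x}^{1/2}\ls\ve_U .
\]
By \eqref{et}, $\tb$ is bounded in $\sS^4$, and by \eqref{deft} so is $\tr Y$. Since $\cC Y=E+x\beb$ is bounded in $\sHb^3$, Lemma \ref{ell} bounds $Y$ in $\sHb^4$.
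\end{proof}

We have shown that $\cN\ls1$. We record the pointwise consequences.

\begin{lemma}\label{pt}
We have
\begin{gather}
|\gamma-\mg|+|\mn\gamma|+|b|+|\nabla b|+|W|+|\eta|+|\etab|+|\omb|\ls\ve x,\qquad|Y|+|\tr X|+|\partial_xb|\ls\ve,\label{pt1}\\
|\Db\cX|+x^{-1}|\Db\omega|\ls\ve(1+|\cX|),\label{pt2}\\
t\le0,\qquad\sqrt{-t(x,1,\theta)}\ge\mu^{-2}\sqrt{f(\theta)}-Cx\,\ve(\theta).\label{pt3}
\end{gather}
\end{lemma}

\begin{proof}
For $\gamma$ and $b$, integrate $D\gamma=2xX$ and $Db=-4\Omega^2(\nabla W-\etab)^\sharp$, and their first angular derivatives. For $\partial_xb$, apply $\partial_x=\Db-\mathcal L_b$ to the second equation and use that $\Db(\nabla W-\etab)=\nabla\omb-\cC Y+2E+x\cY\cZ=O(\ve)$. The rest of \eqref{pt1} and \eqref{pt2} follows from the Sobolev embedding and the equations.

By \eqref{et}, $\sqrt{-t(x,1,\theta)}$ is the $L^2_v$ norm of $\Omega^{-1}|\cX|$. At $x=x_0$ this is at least $\mu^{-2}\sqrt f$, by \eqref{conv}. By \eqref{pt1} and \eqref{pt2}, we have $|\partial_x(\Omega^{-1}|\cX|)|\ls\ve+|\cX|_3$, which is $O(\ve)$ in $L^2_v$. This proves \eqref{pt3}.
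\end{proof}

\subsection{Proofs of Proposition \ref{main} and Theorem \ref{T1}}
\begin{proof}[Proof of Proposition \ref{main}]
Choose $M$ larger than twice the constant in $\cN\ls1$, and then $\ve_0$ small. All of \eqref{boot} is then improved, and by Lemma \ref{init} it holds for $x_1$ near $x_0$. By continuity and local existence, it remains to show that if \eqref{boot} holds for $x<x_1$, then all derivatives of the solution stay bounded as $x\to x_1$. Constants may now depend on $x_0$, $\mu$ and the data.

Let $\cN_n$ be $\cN$ with the orders $4,3$ replaced by $n,n-1$. Suppose that $n\ge5$ and $\cN_{n-1}<\infty$. Repeat Propositions \ref{p1}--\ref{p5} at order $n$ on a subrectangle of side $\tau$, starting from its two past edges, and use
\[
|\phi\phi'|_n\ls|\phi|_n|\phi'|_{n-2}+|\phi|_{n-2}|\phi'|_n
\]
and its analogue at order $n-1$. Each nonlinear term is then linear in $\cN_n$. Its other factor is controlled by $\cN_{n-1}$ in an $\sS$ or $\sG$ norm, and the product is integrated over at least one side of the rectangle. So the coefficient of $\cN_n$ tends to $0$ with $\tau$, uniformly in the position of the rectangle, and the term can be absorbed. Finitely many rectangles cover the region, so $\cN_n<\infty$ for all $n$.

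Every connection or Maxwell component other than $X,\alpha,\omega$ has a $D$-equation. Every one other than $Y,\alb,\omb$ has a $\Db$-equation. (For $\eta$ and $\etab$, use $\eta+\etab=2\nabla W$.) Commuting shows that $\nabla^iD^j(X,\alpha,\omega)$ solves a linear transport equation along $\Lb$. Its coefficients and source involve only fewer $D$-derivatives, or equally many and fewer angular derivatives. In the same way $\nabla^i\Db^j(Y,\alb,\omb,b)$ solves a linear transport equation along $L$. Mixed derivatives are given by the equations. Induction on $j$, and then on $i$, bounds all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We use the Landau--Kolmogorov interpolation inequality for tensors on $S^2$ with values in $L^2(0,1)$. With \eqref{H}, \eqref{fpsi} and $a^{1/2}\le A^{(N+2)/2}$, it gives
\begin{equation}\label{LK}
\|\mn^i\psi\|\ls A^{1-i/N}a^{i/(2N)}\le A^{1+i/2},\qquad i\le N .
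\end{equation}
Take $\mu^2=C_1A$. By \eqref{conv}, the condition \eqref{data} holds with $\ve\equiv\ve_0$ if $C_1$ is large. Also $x_0\le2C_1/C_0<1$ if $C_0$ is large. Now apply Proposition \ref{main}.
\end{proof}

\section{The formation of trapped surfaces}

\subsection{The null expansions of a graph}
Let $\Sigma=\{x=\xi(\theta),\ v=h(\theta)\}$ with $0\le h\le1$, and put $\varphi=-\log\xi$. For graphs with $h$ constant, the following computation is in \cite{KLR}.

\begin{lemma}\label{graph}
Let $\kappa$ be small. Suppose that, on a part of $\Sigma$,
\[
x_0\le\xi\le1,\qquad\ve\xi\le\kappa,\qquad|\mn\xi|\le\min(\kappa,\xi),\qquad|\mn h|\le1 .
\]
Then $\Sigma$ is spacelike there. Its null expansions for $g$ are negative multiples of
\[
T_{\rm out}=T_p+c_1T_q\qquad\text{and}\qquad T_{\rm in}=T_q+c_2T_p,
\]
where $c_1=(1+O(\kappa))|\mn\xi|^2$, $c_2=O(|\mn h|)$, and
\begin{align*}
T_p&=-\md\xi-(1+O(\kappa))\,\xi(\mu^{-2}+\tfrac12\xi t)+O\big(\kappa|\mn^2\xi|+\kappa|\mn\xi|+\xi|X||\mn\xi||\mn h|\big),\\
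T_q&=-\md h+\frac{1+O(\kappa)}\xi+O\big(\ve_0+\kappa|\mn^2h|+(\xi|X|+|\omega|)|\mn h|^2\big).
\end{align*}
Consequently,
\begin{multline}\label{out}
T_{\rm out}=\xi\Big[\md\varphi-(1+O(\kappa))(\mu^{-2}+\tfrac12\xi t)\Big]-c_1\md h+O\big(\kappa|\mn^2\xi|+\kappa|\mn\xi|\big)\\
+O\big(\xi|X||\mn\xi||\mn h|\big)+c_1O\big(\kappa|\mn^2h|+(\xi|X|+|\omega|)|\mn h|^2\big).
\end{multline}
On an open set where $h\equiv0$ no size condition is needed, and exactly $T_{\rm out}=\xi(\md\varphi-\mu^{-2})$ and $T_{\rm in}=1/\xi$.
\end{lemma}

\begin{proof}
Gradients and Hessians refer to $\tilde g$. The functions $p=x-\xi$ and $q=v-h$ vanish on $\Sigma$, and
\[
Lp=0,\qquad\Lb p=1-b\cdot\nabla\xi,\qquad Lq=1,\qquad\Lb q=-b\cdot\nabla h .
\]
Thus $|\grad p|^2=|\nabla\xi|^2$, $|\grad q|^2=O(|\nabla h|)$ and $\tilde g(\grad p,\grad q)=-\frac12+O(\kappa)$. Solving a quadratic equation shows that the future null normals are $-\grad(p+c_1q)$ and $-\grad(q+c_2p)$, with $c_1,c_2$ as stated.

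For $w=p,q$, the conformal change to $g$ shows that the expansion along $-\grad w$ is $-T_w$, where
\[
T_w=\tr_\Sigma\Hess w+\frac{Lw}{x\Omega^2}.
\]
Let $e_A$ be $\gamma$-orthonormal. The components of $\Hess w$ are
\begin{align*}
(A,B)&:\ \nabla^2_{AB}w-\tfrac1{2\Omega^2}(xX_{AB}\Lb w+Y_{AB}Lw),&(\Lb,L)&:\ \Lb Lw-2\Omega^2\eta\cdot\nabla w,\\
(A,L)&:\ \nabla_ALw-xX_A{}^B\nabla_Bw-\etab_ALw,&(L,L)&:\ LLw-2\omega Lw,\\
(A,\Lb)&:\ \nabla_A\Lb w-Y_A{}^B\nabla_Bw-\eta_A\Lb w,&(\Lb,\Lb)&:\ \Lb\Lb w-2\omb\Lb w .
\end{align*}
The tangent plane of $\Sigma$ has a basis $e_A+\xi_A\Lb+h_AL$ with $|\xi_A|\ls|\nabla\xi|$ and $|h_A|\ls|\nabla h|$. In this basis the induced metric is $\delta_{AB}-2\Omega^2(\xi_Ah_B+\xi_Bh_A)$. Take the trace and use \eqref{pt1} and \eqref{deft}. The trace-free part of $X$ appears only through the $(A,L)$ components and the correction to $\delta_{AB}$, which accounts for the factors $|\mn h|$. This gives $T_p$ and $T_q$.

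Formula \eqref{out} follows from $-\md\xi+|\mn\xi|^2/\xi=\xi\md\varphi$. On $v=0$ every error term vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We may assume that $f$ is maximal at $\theta_0$ and that $C_2\ge1$, so that $A^2=f(\theta_0)$. Use the solution from Theorem \ref{T1}, with $\mu^2=C_1A$ and $\ve\equiv\ve_0$. We regard $C_1$ and $\ve_0$ as fixed. We shall choose, in this order, large constants $J$ and $J'$, a small constant $\delta$, and then $C_2$ and $C_0$.

\emph{The data near $\theta_0$.} Put $\lambda=(a^{1/2}/A)^{1/N}\gtrsim1$. The hypothesis gives $\lambda^2\le C_2^{-1/2}A$, so $\lambda/\mu\le\delta^2$ if $C_2$ is large. By \eqref{LK} and \eqref{conv}, on $x=x_0$,
\begin{equation}\label{slow}
\|\mn^i(\hat X,\alpha)\|_{L^2_v}\ls\delta^{2i}\quad(i\le2),\qquad\mu^{-2}\ls\delta^4 .
\end{equation}
Let $z$ be $\delta^2$ times the squared chordal distance from $\theta_0$ on the sphere of radius $\mu$. Then
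\begin{equation}\label{z}
\md z=4\delta^2-2\mu^{-2}z,\qquad|\mn z|^2=4\delta^2z-\mu^{-2}z^2 .
\end{equation}
The disc $\{z\le3\}$ has radius $O(1/\delta)$. By \eqref{slow} and \eqref{fpsi}, $\mu^{-4}f\gtrsim1$ on this disc. So \eqref{pt3} gives
\begin{equation}\label{tlow}
-t(x,1,\theta)\gtrsim1\qquad\text{for }z\le3\text{ and }x\text{ small}.
\end{equation}
By \eqref{slow} and the Sobolev inequality at scale $1/\delta$, there is a smooth function $\Lambda(v)\ge1$ with $\int_0^1\Lambda^2dv\ls1$ and $|\cX(x_0,v,\theta)|\le\Lambda(v)$ for $z\le3$. Integrating \eqref{pt2} along $\Lb$, with $\omega=0$ at $x_0$, we obtain
\begin{equation}\label{Lam}
|X|\ls\Lambda(v),\qquad|\omega|\ls x^2\Lambda(v)\qquad\text{for }z\le2 .
\end{equation}

\emph{The surface.} Fix a smooth positive function $Z$ on $[0,\infty)$ with $Z(z)=ze^{-1/z}$ for $z\ge1$, and set
\[
\xi=J\delta^2Z(z).
\]
By \eqref{z}, $\md\log z=-\mu^{-2}$ and $\md z^{-1}=4\delta^2z^{-2}$. (The profile $\xi\propto z$ is the null plane section considered in \cite{Le}.) Hence
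\begin{equation}\label{super}
\md\varphi-\mu^{-2}=4\delta^2z^{-2}\quad(z\ge1),\qquad|\md\varphi|\le C\delta^2\quad(z\le1),
\end{equation}
with $C$ independent of $J$.

Fix a smooth function $s(z)$ with values in $[0,1]$, equal to $1$ for $z\le1$ and to $0$ for $z\ge2$. Put $\Theta=J'\Lambda^2$, and define $h$ by
\[
V(h)=V(1)\,s(z),\qquad V(v)=\int_0^v\exp\Big(\int_0^{v'}\Theta\Big)dv' .
\]
Then $h=1$ for $z\le1$ and $h=0$ for $z\ge2$. With constants that depend on $J'$ but not on $\delta$,
\begin{equation}\label{hh}
|\mn h|\ls\delta,\qquad\mn^2h=-\Theta(h)\,\mn h\otimes\mn h+O(\delta^2).
\end{equation}
On $z\le2$ we have $\xi\approx\delta^2$, $|\mn\xi|\ls\delta^3$ and $|\mn^2\xi|\ls\delta^4$, with constants that depend on $J$. Also $\xi\ge x_0$ everywhere, if $C_0$ is large. So Lemma \ref{graph} applies on $z\le2$ with $\kappa\approx\delta^2$.

\emph{The cap $z\le1$.} Here $h=1$, so $T_{\rm in}=T_q>0$. By \eqref{out}, \eqref{super} and \eqref{tlow},
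\[
T_{\rm out}\ge\xi\,(cJ-C)\,\delta^2-O(\delta^5),
\]
with $c,C>0$ independent of $J$. Fix $J$ with $cJ\ge2C$. Then $T_{\rm out}>0$ for small $\delta$.

\emph{The annulus $1\le z\le2$.} Here $c_1\approx\delta^6$ by \eqref{z}, and $t\le0$. Insert \eqref{Lam}, \eqref{super} and \eqref{hh} in \eqref{out}. For small $\delta$, the last error term in \eqref{out} is absorbed by $c_1\Theta|\mn h|^2$, up to $O(\delta^{10})$. We obtain
\[
T_{\rm out}\ge c\,\delta^4+c\,\delta^6J'\Lambda^2|\mn h|^2-C\delta^5\Lambda|\mn h|-C'\delta^5 ,
\]
where $c$ and $C$ do not depend on $J'$. Since
\[
C\delta^5\Lambda|\mn h|\le\frac c2\,\delta^4+\frac{C^2}{2c}\,\delta^6\Lambda^2|\mn h|^2,
\]
the choice $J'=1+C^2/c^2$ makes $T_{\rm out}>0$ for small $\delta$. In the same way,
\[
T_{\rm in}\ge\frac1{2\xi}+\frac12\Theta|\mn h|^2-C'\big(1+\delta^5\Lambda|\mn h|\big)>0 .
\]

\emph{The exterior $z\ge2$.} Here $\Sigma$ lies on $\Hb_0$. By \eqref{super} and the last statement of Lemma \ref{graph}, $T_{\rm out}>0$ and $T_{\rm in}>0$.

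Thus $\Sigma$ is a smooth trapped sphere. The solution exists near the compact set $\Sigma\cap\Hb_0$ by local existence, and trapping is an open condition. So $\Sigma$ can also be moved into the interior of the development. \qed

\subsection{Proof of Theorem \ref{T3}}
By Theorem \ref{T2} we may assume that $\sup f<C_2a^{2/(N+2)}$. Since $f\le2a$, a large $C_3$ forces $a$ to be large. Take $\mu^2=a^{1/(N+1)}$, let $d$ be the $\mg$-distance, and put
\[
\Phi=\mu^{-2}\|\psi\|,\qquad w(\theta)=\max_{\theta'}e^{-d(\theta,\theta')}\Phi(\theta'),\qquad w_0=(C_3/2)^{1/2}\mu^{-1}.
\]
By \eqref{fpsi}, $w_0\le w\ls\mu^{-2/(N+2)}$. By \eqref{conv}, the $N$-th derivatives of the rescaled data have $L^2_v$ norm at most $\mu^{-2-N}a^{1/2}=\mu^{-1}\le w$. Interpolation on unit discs then gives \eqref{data} with the envelope $\ve=Cw$. So Proposition \ref{main} applies.

Call $\theta$ a \emph{peak} if $\Phi(\theta)=w(\theta)$. The maximum defining $w(\theta)$ is attained at a peak $\theta'$, and $d(\theta,\theta')\le\log(w(\theta')/w_0)$. Choose a maximal $2$-separated set of peaks $\theta_j$, and put
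\[
d_j=4+\log\frac{w(\theta_j)}{w_0}\ls\log\mu .
\]
Then the discs $B(\theta_j,d_j)$ cover the sphere.

By \eqref{data}, $\Phi$ is locally Lipschitz with constant $O(w)$. Together with \eqref{pt3}, this gives constants $r_0,x_*\in(0,\frac12)$, independent of $C_3$, such that for $x\le2x_*$
\begin{equation}\label{core}
-t(x,1,\cdot)\gtrsim w(\theta_j)^2\gtrsim C_3\mu^{-2}d_j^2\qquad\text{on }B(\theta_j,r_0).
\end{equation}
The discs $B(\theta_j,r_0)$ are disjoint.

Take a smooth radial function about $\theta_j$ with values in $[0,2\mu^{-2}]$, equal to $2\mu^{-2}$ on $B(\theta_j,d_j)$ and supported in $B(\theta_j,2d_j)$. Subtract a radial bump supported in $B(\theta_j,r_0)$, of height $O(\mu^{-2}d_j^2)$, so that the integral vanishes. The result is $\md\varphi_j$ for a radial function $\varphi_j$ supported in $B(\theta_j,2d_j)$, and $\|\varphi_j\|_{C^2}\ls\mu^{-2}\log^4\mu$.

At most $O(\log^2\mu)$ of these supports overlap at any point. So $\varphi_*=\sum_j\varphi_j$ satisfies
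\[
\|\varphi_*\|_{C^2}\ls\mu^{-2}\log^6\mu,\qquad\md\varphi_*\ge2\mu^{-2}-C\mu^{-2}\sum_jd_j^2\,\mathbf 1_{B(\theta_j,r_0)} .
\]
Apply Lemma \ref{graph} with $h\equiv1$, $\xi=x_*e^{-\varphi_*}$ and $\kappa\approx\mu^{-2/(N+2)}$. Then $T_{\rm in}>0$, and
\[
\frac{T_{\rm out}}\xi\ge\md\varphi_*-\mu^{-2}+\frac14\xi|t|-O(\kappa\mu^{-2}\log^6\mu).
\]
Outside the discs $B(\theta_j,r_0)$ this is positive for large $\mu$. Inside them it is positive by \eqref{core}, if $C_3$ is large. \qed

\section{A scaling argument}\label{scal}

\subsection{A spacetime rescaling}
The map $(g,F)\mapsto(\ell^2g,\ell F)$ preserves \eqref{EM} and $\psi$, and it multiplies $u$, $\ub$ and $f$ by $\ell$. So all four theorems hold for a pulse $0\le\ub\le\ell$ of any width. One replaces $\int_0^1$ by $\ell^{-1}\int_0^\ell$ in $\|\cdot\|$, assumes $|u_\infty|\ge C_0\ell a^{1/2}$, and defines $f$ by the integral over $[0,\ell]$. The thresholds become $C_2\ell a^{2/(N+2)}$ and $C_3\ell a^{1/(N+1)}$.

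\subsection{A weak wave}
We use the following theorem of K\'ann\'ar \cite{Ka}; see \cite[Lemma 3 and Theorem 1]{HVZ}.

\emph{Prescribe smooth free data for the conformal vacuum equations on past null infinity $\mathcal I^-$, on an incoming null hypersurface, and on the sphere where they meet. The free datum on $\mathcal I^-$ is the radiation field. Then there is a unique smooth solution in a neighbourhood of that sphere, to its future. In particular the conformal metric, and the Weyl tensor divided by the conformal factor, are smooth up to $\mathcal I^-$.}

In Minkowski space, with radius $r=v-u$, take the incoming cone $\{v=v_0\}$, $v_0>0$, with its Minkowskian data. Choose a radiation field that vanishes to infinite order at $v=v_0$, and is nonzero over the north pole for $v>v_0$. All transversal derivatives on the cone then take their Minkowskian values, so the solution joins smoothly to the flat region $v\le v_0$. By local existence it extends along the cone up to $u=v_0/2$, in a thin slab $v_0\le v\le v_1$.

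Extend $u$ as an optical function, and put $x=1/(v_0-u)$. Then $x^2g$ is smooth up to $\mathcal I^-=\{x=0\}$. It has the form \eqref{gt} with $\mu=1$, and we choose $v$ so that $\Omega=1$ on $\mathcal I^-$. Since $x$ is optical, $\gamma=\mg$ on $\mathcal I^-$. Hence $\tr X$ is smooth up to $x=0$, and it equals $2$ on $v=v_0$. By compactness, $\tr X>0$ throughout the slab if the slab is thin. After a dilation we may assume that $v_0<1<v_1$. Let $\Psi(v,\theta)$ be the value on $\mathcal I^-$ of the operator $x^{-1}\operatorname{Riem}(\cdot,\partial_v)\partial_v$ on the tangent planes of the spheres. This is the radiation field.

The region $\{0\le v\le v_1,\ u<0\}$ contains no trapped surface. Indeed, let $\Sigma$ be a closed spacelike surface in it. At a minimum of $u|_\Sigma$, the null vector $-\grad u$ is normal to $\Sigma$, and the expansion along it is
\[
\Delta_\Sigma u-\tr_\Sigma\Hess u\ \ge\ \frac{\tr\Pi}{2\Omega^2}\ >\ 0 .
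\]

\subsection{Proof of Theorem \ref{T4}}
Let $O$ be the point $u=v=0$ of the flat region. For $\lambda\ge1$, consider the metric $\lambda^2g$ and the inertial frame at $O$ boosted along the polar axis with rapidity $\log\lambda$. With $\vartheta$ the polar angle, put
\[
\varkappa=\frac{1+\cos\vartheta}2+\lambda^{-2}\,\frac{1-\cos\vartheta}2\le1 .
\]
On the past light cone of $O$, the new radius is $\lambda^2\varkappa r$, and the new unit sphere has the metric $(\lambda\varkappa)^{-2}\mg$.

Take this cone as $\Hb_0$. Let $H_{u_\infty}$ be the outgoing null hypersurface from its sphere of new radius $T=|u_\infty|$. Let $L'$ be the affine generator of $H_{u_\infty}$, normalized as in Section 2, with parameter $\ub\in[0,1]$. The data induced on $\Hb_0$ are Minkowskian.

Fix $\lambda$ and let $T\to\infty$. In the conformal metric, the initial spheres depend smoothly on $1/T$ and converge to a section of $\mathcal I^-$. The same is then true of their null normal geodesics, which converge to generators of $\mathcal I^-$. The angular part of $L'$ is $O(1/T)$, so $L'x=O(T^{-2})$ because $L'$ is null. Hence, in $C^\infty$,
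\[
Tx\to\lambda^2\varkappa,\qquad L'\to\varkappa\,\partial_v,\qquad v\to\varkappa\ub .
\]
In particular $H_{u_\infty}$ stays in $\{v<v_1\}$ for large $T$, and
\[
T\operatorname{Riem}(\cdot,L')L'\to\lambda^2\varkappa^3\,\Psi(\varkappa\ub,\theta).
\]
The shape operator $S$ of $H_{u_\infty}$ solves $\nabla_{L'}S+S^2=-\operatorname{Riem}(\cdot,L')L'$, with $S=T^{-1}\mathrm{Id}$ initially. Its trace-free part therefore satisfies
\begin{equation}\label{lim}
T\hat S\to-\lambda^2\varkappa^2\int_0^{\varkappa\ub}\Psi(v,\theta)\,dv\qquad\text{in }C^\infty .
\end{equation}
Lowering an index with the new round metric gives the limit of $\psi$.

The limit in \eqref{lim} is supported where $\varkappa\ge v_0$. There $\varkappa$ and its derivatives are bounded uniformly in $\lambda$, and a derivative on the new unit sphere costs a factor $O(\lambda)$. At the north pole $\varkappa=1$, and $\Psi$ does not vanish for $v_0<v<1$. So for large $T$,
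\[
|\partial_{\ub}^j\mn^i\psi|\ls\lambda^{2+i}\quad(i\le N,\ j\le3),\qquad\sup f\gtrsim\lambda^4 ,
\]
with constants independent of $\lambda$. Choose $\lambda$ so that $a=C\lambda^{2N+4}$, with $C$ large. Then \eqref{H} holds, and $\sup f\ge c\,a^{2/(N+2)}$.

Finally, consider the future domain of dependence of the data. It misses the causal future of $O$, so it lies in $\{u<0\}$. It also lies in $\{v\le\max_{H_{u_\infty}}v\}$, since from any other point the past-directed curve along $\Lb$ misses the data. Its closure is thus a compact subset of a larger smooth solution, so it is the whole maximal development. By the previous subsection, it contains no trapped surface. \qed

\end{document}
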